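\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Construction}[Theorem]{Construction}
\numberwithin{equation}{section}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\expec}{\mathbb{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\whp}{{\bf whp}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\title{The diameter of random Cayley graphs of the symmetric group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Cayley graph generated by $r$ independent uniform permutations of $n$ points, and prove that with high probability its diameter is at most $n^{1+2^{1-r}}(\log n)^{8r}$. For two generators the exponent is $3/2$, against the exponent $2$ of Helfgott, Seress and Zuk. When $r\to\infty$, however slowly, the diameter is $n^{1+o(1)}$. This matches the counting lower bound and settles the exponent in that regime. The conjectured bound $O(n\log n)$ for fixed $r$ remains open.

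We also show that short random words act almost uniformly on $k$-tuples for $k$ up to about $n^{1-2^{1-r}}$, and that two random generators give girth at least $\sqrt n/100$. The proofs use an exploration resembling the one by uniform marks, with thinning of repeated marks, that Bhamidi, van der Hofstad and Hooghiemstra used for first passage percolation on the Erd\H{o}s--R\'enyi random graph.
\end{abstract}

\noindent{\bf MSC subject classification.} 20B30, 05C25, 05C80, 60B15.

\section{Introduction}

A basic question about a finite group is how long a word in given generators must be in order to express an arbitrary element. For the symmetric group $S_n$, Babai's conjecture predicts a polynomial bound for every generating set \cite{BS}. Random generators should do much better. Two uniform permutations generate $A_n$ or $S_n$ with high probability \cite{Dix}, and counting words shows that the diameter is at least of order $n\log n$. This is expected to be the true order, as would follow if random Cayley graphs of $S_n$ are expanders. See \cite{Lub,HSZ} for background.

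The upper bound was lowered from quasi-polynomial \cite{BHe} to $n^{7+o(1)}$ \cite{BHa}, then to $O(n^3\log n)$ \cite{SP}, and then to $n^2(\log n)^{O(1)}$ by Helfgott, Seress and Zuk \cite{HSZ}. The last bound comes from building a $3$-cycle as a word of length about $n$ and multiplying about $n$ conjugates of it. Our aim is to get well below this quadratic bound, and down to the optimal exponent $1$ when the number of generators grows.

The method has a parallel in a different subject. In \cite{BHH}, Bhamidi, van der Hofstad and Hooghiemstra explore a random graph by giving each new individual a uniform mark, and thin the individuals whose mark has been seen before. Thinning is negligible for clusters of size about $\sqrt n$, and two clusters are joined when a fresh mark of one hits the other. We use three similar ingredients: marks, thinning and a fresh connection. Edge weights and continuous time play no role here. Three difficulties arise.
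\begin{enumerate}
\item[(a)] Our clusters are bundles of many trajectories that follow the same word, and they intersect each other very often. We therefore thin a trajectory only when one designated edge of it is used twice.
\item[(b)] We need the probability that all trajectories close up at once, which is super-polynomially small. Excessive thinning must be excluded at this precision.
\item[(c)] With two generators the method stops at tuples of size $\sqrt n$. To go further, we iterate it, and each additional generator supplies a new stock of fresh marks.
\end{enumerate}

\section{Results}

Let $\pi_1,\dots,\pi_r$ be independent uniform permutations of $[n]=\{1,\dots,n\}$, acting on the right. Let $\Gamma_{n,r}$ be the Cayley graph of the group that they generate, with respect to the letters $\pi_i^{\pm1}$. We write $|g|$ for the least length of a word representing $g$, and $\supp g$ for the set of points moved by $g$. The set of $k$-tuples of distinct points is $[n]_k$, and its size is $(n)_k$. An event holds \emph{with high probability} (\whp) if its probability tends to $1$ as $n\to\infty$. Logarithms are natural, $C$ denotes absolute constants, and $n$ exceeds a sufficiently large absolute constant.

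\begin{Theorem}[Upper bound on the diameter]\label{thm:diam}
Let $2\le r\le 2\log\log n$. Then \whp\ the group $\langle\pi_1,\dots,\pi_r\rangle$ contains $A_n$, and
\[
\diam\Gamma_{n,r}\le n^{1+2^{1-r}}(\log n)^{8r}.
\]
\end{Theorem}

\begin{Corollary}[The exponent for a growing number of generators]\label{cor}
If $r\to\infty$ and $\log r=n^{o(1)}$, then \whp\ $\diam\Gamma_{n,r}=n^{1+o(1)}$. If $r\ge1+\log_2\log n$, then \whp\ $\diam\Gamma_{n,r}\le n\,\e^{C(\log\log n)^2}$.
\end{Corollary}

The main work lies in a statement about tuples. A \emph{word law} is a probability distribution $\nu$ on finitely many words, chosen without reference to the values of the permutations. Its length $m(\nu)$ is the largest number of letters in these words. It is \emph{symmetric} if it is invariant under formal inversion. Given the permutations, we call $\nu$ \emph{$k$-uniform} if
\begin{equation}\label{eq:unif}
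\tfrac12\le (n)_j\,\nu(u: xu=y)\le2\qquad\text{for all }j\le k\text{ and }x,y\in[n]_j .
\end{equation}
The case $j=k$ implies the others by summation.

\begin{Theorem}[Uniformity on long tuples]\label{thm:tuples}
Let $2\le r\le2\log\log n$. There are an integer $k_r$ and a symmetric word law $\nu_r$ in $\pi_1,\dots,\pi_r$ with
\[
\frac{n^{1-2^{1-r}}}{4\log^{10}n}\le k_r\le\frac n{\log^{10}n},\qquad m(\nu_r)\le k_r(\log n)^{5r-2},
\]
such that $\nu_r$ is \whp\ $k_r$-uniform.
\end{Theorem}

For fixed $r$ the length is optimal up to logarithmic factors, again by counting words. The same exploration also excludes short relations:

\begin{Theorem}[Absence of short cycles]\label{thm:girth}
With high probability, no non-empty reduced word in $\pi_1,\pi_2$ of length at most $\sqrt n/100$ equals the identity.
\end{Theorem}

\begin{Remark}[What is not proved]
For fixed $r$, Theorem \ref{thm:diam} falls short of the conjectured order $n\log n$. We also do not prove that $\Gamma_{n,r}$ is an expander.
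\end{Remark}

Let us compare with the closest results known to us. For a bounded number of generators these are the quadratic bounds in \cite{HSZ} and, for three generators, in \cite{EJ}. The theorem of Alon and Roichman \cite{AR} gives expansion, but needs of order $n\log n$ generators. Expansion on $k$-tuples was proved for fixed $k$ in \cite{FJRST}, and Cassidy \cite{Cas} obtained the optimal spectral gap for $k\le n^{1/12-o(1)}$. His result is more precise than Theorem \ref{thm:tuples} in its range. Inserted in the argument of Section \ref{sec:main}, it would give the diameter exponent $23/12$. For the girth, a bound of order $\sqrt{n\log n}$ was stated in \cite{GHSSV}. Eberhard \cite{Eb} pointed out a gap in that proof and established the order $n^{1/3}$.

Several of our tools have precedents. Revealing random permutations along trajectories goes back to Broder and Shamir \cite{BrS}. Playing a trace bound against eigenvalue multiplicities is the method of Sarnak and Xue \cite{SX}. In Section \ref{sec:main}, the words $\pi_1^i\pi_2$ are used in the spirit of \cite{BHa,SP}, and the reduction of supports by commutators follows Babai, Beals and Seress \cite{BBS}. Producing a conjugacy class of large support from a highly transitive family is an idea of Kassabov \cite{Kas}.

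\section{Setting up the proofs}\label{sec:stage}

The plan is as follows. Place $K$ walkers on distinct points and let them follow a random word $w$, made of $T$ blocks. Each block consists of a designated letter, the \emph{key letter}, between two words drawn from a law that is already $k$-uniform. We want the probability that all walkers return to their starting points.

Choose a block. Grow one cluster forwards from the start of $w$ and another backwards from its end, both up to the key letter of that block. The walkers return exactly when $K$ specified edges join the two clusters. Each such edge that has not been met before is present with probability about $1/n$. A walker whose edge has been met before is thinned.

If the word uses the key generator about $T$ times, then few edges are met twice when $KT\ll n$. On the other hand, $k$-uniformity makes heavy thinning in most blocks less likely than $n^{-K}$ once $kT\gg K$. Ignoring logarithms, both conditions can be met for $K$ up to $\sqrt{nk}$. Starting from $k=1$, this gives $n^{1/2},n^{3/4},n^{7/8},\dots$. Finally, a $k$-uniform law lets us replace the $3$-cycles of \cite{HSZ} by elements with support of order $k$, and only about $n/k$ of these are needed.

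The rest of the paper is arranged as follows.
\begin{itemize}
\item[(1)] Section \ref{sec:rep} turns a bound on return probabilities into uniformity.
\item[(2)] Sections \ref{sec:marks} and \ref{sec:walk} define the exploration and the walk.
\item[(3)] Section \ref{sec:conn} bounds the thinning and the connection probability.
\item[(4)] Section \ref{sec:main} deduces the results of Section 2.
\end{itemize}

\subsection{From return probabilities to uniformity}\label{sec:rep}

Let $\rho_\lambda$ be the unitary irreducible representation of $S_n$ indexed by the partition $\lambda$. Its \emph{level} is $j=n-\lambda_1$. Let $f_\lambda$ be the number of standard tableaux of shape $(\lambda_2,\lambda_3,\dots)$. We use the following standard facts \cite[Chapter 2]{Sag}. By Young's rule, for $K\le n/2$ the multiplicity of $\rho_\lambda$ in $\ell^2([n]_K)$ is $\binom Kj f_\lambda$, which is zero when $j>K$. Moreover,
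\begin{equation}\label{eq:dim}
\dim\rho_\lambda\le\binom njf_\lambda,\qquad\sum_{\lambda\text{ of level }j}f_\lambda^2\le j!.
\end{equation}

\begin{Proposition}[Return probabilities imply uniformity]\label{prop:rep}
Let $b$ be a random word with a symmetric law, let $T$ be even, and let $w$ be the product of $T$ independent copies of $b$. Let $\GG$ be an event determined by the permutations, and let $1\le k'\le n/\log^{10}n$. Suppose that
\begin{equation}\label{eq:return}
\sum_{x\in[n]_K}\prob(\GG,\ xw=x)\le3\e^{4K/\log n}\qquad\text{for all }1\le K\le k'\lceil\log n\rceil,
\end{equation}
where $\prob$ refers to both the word and the permutations. Let $\nu'$ be the law of the product of $T\lceil3\log n\rceil$ independent copies of $b$. Then
\[
\prob(\GG,\ \nu'\text{ is not }k'\text{-uniform})\le C/\log n .
\]
\end{Proposition}

\begin{proof}
Given the permutations, let $M_\lambda$ be the average of $\rho_\lambda(b)$ over $b$. It is self-adjoint. The left side of \eqref{eq:return} is the expectation, on $\GG$, of the trace of the $T$th power of the averaging operator on $\ell^2([n]_K)$. Since $T$ is even, this trace is at least
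\[
\binom Kj\max_{\lambda\text{ of level }j}\|M_\lambda\|^T .
\]
For $1\le j\le k'$ take $K=j\lceil\log n\rceil$. Then $\binom Kj\ge(\log n)^j$ and $4K/\log n\le8j$. By Markov's inequality,
\[
\prob\Big(\GG,\ \max_{\lambda\text{ of level }j}\|M_\lambda\|^T>\e^{-j}\Big)\le3\Big(\frac{\e^9}{\log n}\Big)^j .
\]
The sum over $j$ is at most $C/\log n$. Outside these events, on $\GG$, the average of $\rho_\lambda$ under $\nu'$ has norm at most $n^{-3j}$ for every $\lambda$ of level $1\le j\le k'$.

Let $\Pi_\lambda$ be the projection of $\ell^2([n]_{k'})$ onto its $\lambda$-isotypic component. It commutes with the transitive action of $S_n$, so $\|\Pi_\lambda\delta_x\|^2=\operatorname{rank}\Pi_\lambda/(n)_{k'}$ for every $x$. By \eqref{eq:dim}, the ranks at level $j$ add up to at most $\binom{k'}j\binom njj!\le n^{2j}$. The trivial representation contributes $1/(n)_{k'}$ to $\nu'(u:xu=y)$. Hence Cauchy--Schwarz gives
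\[
\big|(n)_{k'}\,\nu'(u:xu=y)-1\big|\le\sum_{j\ge1}n^{2j}n^{-3j}\le\tfrac12 . \qedhere
\]
\end{proof}

\section{Marked trajectories and their thinning}

\subsection{Marked exploration of random permutations}\label{sec:marks}

For a generator $\pi$ and a point $z$, we call $(\pi,z,z\pi)$ the \emph{$\pi$-edge with tail $z$}. A walker at $z$ that reads the letter $\pi$ crosses the edge with tail $z$. One that reads $\pi^{-1}$ crosses the edge with tail $z\pi^{-1}$.

We reveal edges only when a walker needs them. The unknown endpoint of a new edge is then a uniform mark among those still available. An exploration may also \emph{name} a triple $(\pi,z,z')$, as a function of what it has seen.

\begin{Lemma}[Fresh edges]\label{lem:fresh}
Suppose that an exploration reveals some edges and then names $s$ distinct triples, none of which is a revealed edge. Suppose that at most $R<n$ triples are revealed or named in total. Then the conditional probability that all named triples are edges is at most $(n-R)^{-s}$.
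\end{Lemma}

\begin{proof}
Test the triples in turn. Given the edges known so far, a triple either conflicts with one of them, or requires a uniform mark among at least $n-R$ to take one specified value.
\end{proof}

Consider a walker following a reduced word, and the first time $t$ at which it revisits a point. The edge crossed at time $t$ has not been crossed before. Indeed, the only earlier edge at the walker's current position is the one by which it arrived, and the word is reduced. Apply Lemma \ref{lem:fresh}, and sum over $t$ and the time of the earlier visit. For a non-empty reduced word $v$ of length at most $L<n$, this gives
\begin{equation}\label{eq:fix}
\prob(zv=z)\le L^2/(n-L).
\end{equation}

\subsection{The walk and its keys}\label{sec:walk}

We treat two settings at once. Each specifies a symmetric word law $\nu$ of length at most $m$, an integer $k$, a key generator $c$, a word $\gamma$ containing $c$ once, an integer $q$ and an event $\GG$.

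\medskip\noindent{\bf Setting A (a new generator).} Here $r\ge3$, and $\nu$ is any symmetric word law in $\pi_1,\dots,\pi_{r-1}$ of length at most $m$, with $m\ge1$. We take $1\le k\le n/\log^{10}n$, $\gamma=c=\pi_r$, $q=1$ and $\GG=\{\nu\text{ is $k$-uniform}\}$.

\medskip\noindent{\bf Setting B (two generators).} Write $\sigma=\pi_1$ and $\tau=\pi_2$, and put $m=\lceil\log^2n\rceil$ and $l=\lceil\log n\rceil$. Let $\nu$ be the law of $m$ independent steps, each of which is empty with probability $1/2$ and otherwise uniform on $\{\sigma^{\pm1},\tau^{\pm1}\}$. We take $k=1$, $c=\sigma$, $\gamma=\tau^l\sigma\tau^l$ and $q=2m+1$. The event $\GG$ is defined in \eqref{eq:G} below.

\medskip
In both settings put
\begin{equation}\label{eq:par}
\eps=\frac1{\log^2n},\qquad k'=\Big\lfloor\frac{\sqrt{nk}}{\log^5n}\Big\rfloor,\qquad K_*=k'\lceil\log n\rceil,\qquad
T=2\Big\lceil8\log^3n+\frac{K_*\log n}k\Big\rceil .
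\end{equation}
Then $k\le k'\le n/\log^{10}n$. Moreover $K_*T\le C(k'\log^4n+k'^2\log^3n/k)$. This is at most $Cn/\log^6n$ in Setting A and at most $Cn/\log^7n$ in Setting B. In both cases,
\begin{equation}\label{eq:eta}
\eta:=K_*Tq/n\le\eps^2 .
\end{equation}

\begin{Construction}[Blocks, keys and thinning]\label{con}
Fix $1\le K\le K_*$.
\begin{enumerate}
\item[(1)] Let $w=b_1\cdots b_T$, with $b_t=u_t\gamma^{s_t}u_t'$. The $u_t,u_t'$ have law $\nu$, the $s_t$ are uniform signs, and all are independent. No cancellations are performed.
\item[(2)] Start $K$ walkers at a uniform $x\in[n]_K$, and let them all follow $w$.
\item[(3)] The \emph{key} of a walker in block $t$ is the $c$-edge that it crosses within $\gamma^{s_t}$.
\item[(4)] A walker is \emph{thinned in block $t$} if this key is crossed more than once in total, counting all walkers and all letters of $w$. The block is \emph{crowded} if more than $\eps K$ walkers are thinned in it.
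\end{enumerate}
\end{Construction}

The law of a block is symmetric, and a block contains at most $q$ letters $c^{\pm1}$. Thus there are at most $\eta n$ crossings of $c$-edges altogether.

In Setting B, a walker could meet its own key by backtracking. The factors $\tau^l$ are there to prevent this. Given $\sigma$ and $\tau$, let $\zeta$ be the probability that one walker with a uniform starting point crosses its key of block $1$ while reading $u_1$. We set
\begin{equation}\label{eq:G}
\GG=\{\nu\text{ is $2$-uniform and }\zeta\le n^{-1/2}\}.
\end{equation}

\begin{Lemma}[The initial good event]\label{lem:G}
In Setting B, $\GG$ holds \whp.
\end{Lemma}

\begin{proof}
By \cite{FJRST} (see also \cite{BC}), there is a constant $\kappa<1$ such that \whp\ all non-trivial eigenvalues of simple random walk on the Schreier graph of $\sigma,\tau$ on $[n]_2$ are at most $\kappa$. The transition probabilities of $\nu$ on $[n]_2$ then differ from $1/(n)_2$ by at most $((1+\kappa)/2)^m=o(n^{-2})$. So $\nu$ is $2$-uniform.

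Put $\beta=\tau^l$ if $s_1=1$, and $\beta=\tau^{-l}\sigma^{-1}$ if $s_1=-1$. The tail of the key is the position of the walker after $u_1\beta$. Suppose that the key is crossed during $u_1$. Then, for some $0\le i\le m$, the word $v_i\beta$ fixes the position that the walker has before $v_i$, where $v_i$ is the product of the last $i$ steps of $u_1$. Given the word and the permutations, this position is uniform.

In the free group, the law of $v_i$ is constant on spheres. Hence $v_i=\beta^{-1}$ has probability at most $3^{-l}\le1/n$. Otherwise $v_i\beta$ reduces to a non-empty word of length at most $L=m+l+1$, and \eqref{eq:fix} applies. Therefore
\[
\expec\zeta\le(m+1)\Big(\frac1n+\frac{L^2}{n-L}\Big)=o(n^{-1/2}),
\]
and Markov's inequality finishes the proof.
\end{proof}

\subsection{The connection probability}\label{sec:conn}

The main result of this section is the following.

\begin{Proposition}[Return probabilities]\label{prop:return}
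In both settings, the word $w$ of Construction \ref{con} satisfies \eqref{eq:return}.
\end{Proposition}

We first prove two lemmas. The first uses only the randomness of $x$ and $w$, and the second uses only that of $c$. This separation allows $\GG$ to depend on $c$, as it does in Setting B.

\begin{Lemma}[Thinning is rare]\label{lem:thin}
Fix permutations for which $\GG$ holds. Then the probability that at least $T/2$ blocks are crowded is at most $n^{-K}$.
\end{Lemma}

\begin{proof}
Let $X_t$ count the walkers whose key in block $t$ is also crossed in an earlier block, and let $Y_t$ count those whose key is crossed during $u_t$. Define $X_t'$ and $Y_t'$ likewise, with the later blocks and with $u_t'$. The walkers always occupy distinct points, so their keys in one block are distinct. Hence, if block $t$ is crowded, one of these four numbers exceeds $\eps K/4$. Put
\[
a=\min\{k,\lceil\eps K/8\rceil\}\ge1 .
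\]
By \eqref{eq:par}, $aT\ge2K\log n$.

We start with $X_t$. Condition on $x$, the earlier blocks and $s_t$. The tails of the $c$-edges crossed so far form a set $B$ with $|B|\le\eta n$. The tail of a walker's key is obtained from its present position by applying $u_t$ and then a fixed permutation. By $k$-uniformity, any $a$ given walkers all have these tails in $B$ with probability at most $2(|B|)_a/(n)_a\le2\eta^a$. Markov's inequality for $\binom{X_t}a$ bounds the conditional probability that $X_t>\eps K/4$ by
\[
2\eta^a\binom Ka\Big/\binom{\lceil\eps K/4\rceil}a\le2(8\eta/\eps)^a\le(16\eps)^a .
\]
Here we used $\lceil\eps K/4\rceil-a+1\ge\eps K/8$ and \eqref{eq:eta}.

Next consider $Y_t$. It vanishes in Setting A, where $u_t$ does not contain $c$. In Setting B we have $a=1$. Let $\FF_t$ be generated by $x$, the blocks before $t$, $u_t$ and $s_t$, and let $\FF_0$ be trivial. Then $Y_t$ is $\FF_t$-measurable. Given $\FF_{t-1}$, the positions of any two walkers at the start of block $t$ are independent of $(u_t,s_t)$, and their law is at most twice the uniform law on $[n]_2$. For $t\ge2$ this follows from $2$-uniformity applied to $u'_{t-1}$, and for $t=1$ from the choice of $x$.

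For a uniform pair and fixed $(u_t,s_t)$, the second walker crosses the key of the first at a given letter of $u_t$ with probability at most $1/(n-1)$. Adding the chance that a walker crosses its own key, we get
\[
\expec[Y_t\mid\FF_{t-1}]\le K\Big(\frac{2mK}{n-1}+2\zeta\Big)\le K(2\eta+2n^{-1/2})\le4\eps^2K .
\]
So the conditional probability that $Y_t>\eps K/4$ is also at most $(16\eps)^a$.

Now $16\eps\le\e^{-16}$. By successive conditioning and a union bound over sets of blocks, the probability that $X_t>\eps K/4$ for at least $T/8$ values of $t$ is at most $2^T\e^{-2aT}\le\e^{-aT}$. The same holds for $Y_t$.

The map $(x,w)\mapsto(xw,w^{-1})$ preserves the law of $(x,w)$ and reverses all trajectories. It gives the same bounds for $X_t'$ and $Y_t'$. If at least $T/2$ blocks are crowded, one of these four events occurs. The total probability is at most $4\e^{-aT}\le4n^{-2K}\le n^{-K}$.
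\end{proof}

\begin{Lemma}[Joining the two clusters]\label{lem:join}
Fix $x$, the word $w$, a block $t$ and a set $I$ of walkers, and condition on all generators other than $c$. The probability that $xw=x$ and no walker of $I$ is thinned in block $t$ is at most $((1-\eta)n)^{-|I|}$.
\end{Lemma}

\begin{proof}
For each $i\in I$, reveal the trajectory from $x_i$ along $w$, and stop just before the key letter of block $t$. Also reveal the trajectory from $x_i$ backwards from the end of $w$, and stop just after that letter. Name the triple that would join the two stopping points by this letter. At most $\eta n$ triples of $c$ are revealed or named.

On the event in question, the backward trajectories are the true ones, because $xw=x$. So the named triples are the keys of the walkers in $I$. They are distinct, and none has been revealed, since each is crossed only once. Lemma \ref{lem:fresh}, applied to $c$ alone, gives the bound.
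\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:return}]
If fewer than $T/2$ blocks are crowded, then $\frac2T\sum_t\mathbf 1\{t\text{ is not crowded}\}\ge1$. A block that is not crowded has a set of $K-\lfloor\eps K\rfloor$ walkers that are not thinned in it. With $x$ uniform, Lemmas \ref{lem:thin} and \ref{lem:join} therefore give
\[
\prob(\GG,\ xw=x)\le n^{-K}+2\binom K{\lfloor\eps K\rfloor}\big((1-\eta)n\big)^{-(K-\lfloor\eps K\rfloor)} .
\]
Multiply by $(n)_K\le n^K$, and bound the binomial coefficient by $n^{\eps K}$. The left side of \eqref{eq:return} is then at most
\[
1+2n^{2\eps K}(1-\eta)^{-K}\le1+2\exp(2K/\log n+2\eta K)\le3\e^{4K/\log n}. \qedhere
\]
\end{proof}

\section{Proof of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:tuples}]
Put $k_1=1$ and $k_i=\lfloor\sqrt{nk_{i-1}}/\log^5n\rfloor$. Then $k_{i-1}\le k_i\le n/\log^{10}n$. Since $k_i\ge\sqrt{nk_{i-1}}/(2\log^5n)$, induction gives $k_i\ge n^{1-2^{1-i}}/(4\log^{10}n)$.

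Let $\nu_2$ be the law $\nu'$ of Proposition \ref{prop:rep} for the blocks of Setting B. For $i\ge3$, let $\nu_i$ be that law for the blocks of Setting A, with $\nu=\nu_{i-1}$, $k=k_{i-1}$ and $c=\pi_i$. These laws are symmetric and do not depend on the values of the permutations. By Lemma \ref{lem:G} and Propositions \ref{prop:rep} and \ref{prop:return},
\[
\prob(\nu_r\text{ is not $k_r$-uniform})\le o(1)+Cr/\log n=o(1).
\]
In either setting a block has at most $3m$ letters, and $T\le C(k'/k)\log^3n$. Hence $m(\nu')\le m\,(k'/k)\log^5n$. Starting from $m=\lceil\log^2n\rceil\le\log^3n$, we obtain $m(\nu_r)\le k_r(\log n)^{5r-2}$.
\end{proof}

For the diameter we need a short element whose support has size of order $k_r$. We find it in two steps.

\begin{Lemma}[An element with many fixed points]\label{lem:start}
With high probability there is $g\in\langle\pi_1,\pi_2\rangle$ with $|g|\le2n\log n$ and $n/400\le|\supp g|\le n/100$.
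\end{Lemma}

\begin{proof}
Let $E$ be the set of $v\in S_n$ that have a cycle of some length $\ell\in[0.99n,0.995n]$ and satisfy $|\supp v^\ell|\ge n/400$. A uniform permutation has a cycle of a given length $\ell>n/2$ with probability $1/\ell$, and is then uniform on the remaining points. There its sign is uniform, and the expected number of points in cycles of length dividing $\ell$ is at most $2\sqrt n$. Hence the density $p$ of $E$ tends to $\log(0.995/0.99)>0$, and $\langle\mathbf 1_E,\mathrm{sgn}\rangle\to0$.

Write $\sigma=\pi_1$, $\tau=\pi_2$ and $J=\lceil\log n\rceil$. The expected number of fixed points of $\sigma^d$ is at most $d$. So \whp\ each of $\sigma,\dots,\sigma^J$ has at most $\log^3n$ fixed points, and we fix such a $\sigma$. Larsen and Shalev \cite{LaS} proved that a permutation $y$ with $n^{o(1)}$ fixed points satisfies $|\chi(y)|\le\chi(1)^{1/2+o(1)}$, uniformly over the irreducible characters $\chi$. All characters other than $1$ and $\mathrm{sgn}$ have degree at least $n-1$, so for them $\chi(\sigma^d)/\chi(1)=o(1)$, uniformly in $\chi$ and $1\le d\le J$.

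The function $\mathbf 1_E$ is a class function. For $1\le i<i'\le J$, the orthogonality relations and Parseval's identity give
\[
\prob(\sigma^i\tau\in E,\ \sigma^{i'}\tau\in E\mid\sigma)=\sum_\chi\langle\mathbf 1_E,\chi\rangle^2\,\frac{\chi(\sigma^{i'-i})}{\chi(1)}=p^2+o(1).
\]
By Chebyshev's inequality, \whp\ $v=\sigma^i\tau\in E$ for some $i\le J$. Take $g=v^\ell$.
\end{proof}

\begin{Lemma}[Shrinking the support]\label{lem:shrink}
Let $\nu$ be $k$-uniform and of length at most $m$, with $k\ge6$. Let $g$ have support of size $s$, where $k<s\le n/100$. Then there is a commutator $\tilde g$ with
\[
|\tilde g|\le4|g|+4m,\qquad\lfloor k/6\rfloor\le|\supp\tilde g|\le\max\{k,30s^2/n\}.
\]
\end{Lemma}

\begin{proof}
Put $j=\lfloor k/6\rfloor$. Each non-trivial cycle of length $\ell$ contains $\lfloor\ell/2\rfloor\ge\ell/3$ disjoint pairs of consecutive points. So we can choose $j$ disjoint pairs $\{a_i,a_ig\}$ in $\supp g$. Choose also $j$ distinct fixed points $z_i$ of $g$. Let $h$ have law $\nu$, conditioned on
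\[
a_ih=a_i,\qquad(a_ig)h=z_i,\qquad z_ih=a_ig\qquad(1\le i\le j).
\]
This event has positive probability by \eqref{eq:unif}. Put $g'=h^{-1}gh$ and $\tilde g=gg'g^{-1}g'^{-1}$, so that $|\tilde g|\le4|g|+4m$.

The element $g'$ maps $a_i$ to $z_i$ and fixes $a_ig$. Hence $a_igg'=a_ig\ne z_i=a_ig'g$, and $\tilde g$ moves every $a_i$.

Let $D=\supp g\cap\supp g'=\supp g\cap(\supp g)h$. If none of $z,zg,zg'$ lies in $D$, then $zgg'=zg'g$. Thus $|\supp\tilde g|\le3|D|$. The prescribed values of $h$ contribute $j$ points to $D$. By \eqref{eq:unif} for $3j$ and $3j+1$ points, any other point of $\supp g$ is mapped into $\supp g$ with conditional probability at most $4s/(n-3j)\le5s/n$. So some $h$ gives $|D|\le j+5s^2/n$, and then
\[
|\supp\tilde g|\le k/2+15s^2/n\le\max\{k,30s^2/n\}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diam}]
Write $k=k_r$ and $m=m(\nu_r)$, and assume the conclusions of Theorem \ref{thm:tuples} and Lemma \ref{lem:start}. Start from the element in Lemma \ref{lem:start}, whose support exceeds $k$. Apply Lemma \ref{lem:shrink} repeatedly until the support has size at most $k$.

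As long as the size $s_i$ after $i$ steps exceeds $k$, it satisfies $30s_i/n\le0.3^{2^i}$. So we stop after at least one and at most $\lceil\log_2\log n\rceil$ steps. Each step multiplies $|g|+2m$ by at most $4$. We end with $g\in A_n$ such that
\[
k/7\le s:=|\supp g|\le k,\qquad|g|+2m\le8\log^2n\,(n\log n+m).
\]

Let $\mathcal C$ be the conjugacy class of $g$ in $S_n$. The conjugate $y^{-1}gy$ depends only on the restriction of $y$ to $\supp g$. By $k$-uniformity, every such restriction is realized by a word of length at most $m$. Hence every element of $\mathcal C$ has length at most $|g|+2m$. Also $|\mathcal C|\ge\binom ns\ge2^s$.

Liebeck and Shalev \cite[Theorem 1.1]{LiS} proved the following. If $S\ne\{1\}$ is a non-empty conjugation-invariant subset of a finite non-abelian simple group $G$, then $S^N=G$ for every $N\ge C\log|G|/\log|S|$. So each element of $A_n$ is a product of at most $Cn\log n/k$ elements of $\mathcal C$. Its length is therefore at most
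\[
\frac{Cn^2\log^4n}k+\frac{Cnm\log^3n}k\le Cn^{1+2^{1-r}}\log^{14}n+Cn(\log n)^{5r+1}.
\]
Odd elements of the group, if there are any, need one more letter. Since $8r\ge16$ and $8r>5r+1$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply Theorem \ref{thm:diam} to the first $r'=\min\{r,1+\lceil\log_2\log n\rceil\}$ generators. This bounds the length of every even permutation, and hence bounds $\diam\Gamma_{n,r}$ up to an additive $1$. We have $(\log n)^{8r'}\le\e^{C(\log\log n)^2}$. The factor $n^{2^{1-r'}}$ is $n^{o(1)}$ when $r\to\infty$, and at most $\e$ when $r\ge1+\log_2\log n$. For the lower bound, a ball of radius $d$ has at most $(2r+1)^d$ elements, so $\diam\Gamma_{n,r}\ge\log(n!/2)/\log(2r+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:girth}]
Put $L=\lfloor\sqrt n/100\rfloor$ and $K=2\lceil\sqrt n\rceil$, so that $KL\le n/40$. Fix a non-empty reduced word $w$ of length at most $L$. Let $K$ walkers follow $w$ from independent uniform starting points.

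Fix permutations with $w=1$. Then each walker revisits a point. Let $t_i$ be the first time at which walker $i$ does so, and let $s_i<t_i$ be the time of the earlier visit. Call the edge crossed at time $t_i$ its key, and thin the walker if any other walker crosses this edge. At each letter, the edge crossed by another walker has a uniform tail, independent of the start of walker $i$. So walker $i$ is thinned with probability at most $KL/n\le1/40$. Thus, with probability at least $1/2$, some set $I$ of $K/2$ walkers is not thinned.

Now let the permutations be random, and fix the starting points, the set $I$ and the times $(s_i,t_i)_{i\in I}$. Reveal each trajectory $i\in I$ up to time $t_i-1$, and name the triple that would take it to its position at time $s_i$. On the above event these triples are distinct edges and are unrevealed, by the absence of thinning and the observation preceding \eqref{eq:fix}. Lemma \ref{lem:fresh} and a union bound over $I$ and the times give
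\[
\prob(w=1)\le2\cdot2^K\Big(\frac{L^2}{n-KL}\Big)^{K/2}\le2\cdot1000^{-\sqrt n}.
\]
There are at most $2\cdot3^L$ reduced words of length at most $L$, and a union bound completes the proof.
\end{proof}

\end{document}
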